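# Detection implies recovery in spiked Wigner matrices via curvature boosting

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the relation between detecting and recovering a low-rank signal in Gaussian Wigner noise. Below the spectral threshold, both tasks are conjectured to be computationally hard. A recovery algorithm is easily turned into a test, and we prove the converse. Any test with small size and constant power yields an estimator with constant overlap, at the cost of an arbitrarily small increase in signal strength and a polynomial factor in running time. The proof rests on two observations: (i) an estimator that correlates with a subcritical signal must have curvature along that signal; and (ii) black-box calls can locate this curvature, and an independent copy of the data can validate it. Consequently, *the polynomial-time thresholds for strong detection and weak recovery coincide* for every bounded centered prior of any fixed rank. The same argument boosts any correlation above a large constant times $n^{-1/2}$ to a constant.

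## 1 Introduction

In the spiked Wigner model, we observe a symmetric $n\times n$ matrix
$$Y=\sqrt n\,\Theta+W, \tag{1.1}$$
where $\Theta\succeq0$ has low rank and $W$ is Gaussian noise. *Strong detection* asks for a test of $\Theta=0$ whose two error probabilities vanish. *Weak recovery* asks for a unit vector $v$ with $v^\top\Theta v$ bounded away from zero. When $\|\Theta\|>1$, the top eigenpair of $Y$ solves both problems (Baik et al., 2005; Benaych-Georges and Nadakuditi, 2011). For many priors, both remain statistically possible below this threshold (Banks et al., 2018), but are believed to be computationally hard (Lesieur et al., 2017).

These are two different conjectures. A test outputs a single bit, and it need not reveal where the signal is. Indeed, there is strong evidence that detection is easier than recovery in other planted problems (Schramm and Wein, 2022; Bresler and Jiang, 2023). We ask whether such a gap can occur in (1.1). Section 1.1 reviews what is known, and Section 1.2 describes our answer.

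### 1.1 Existing approaches for relating detection and recovery

Without computational constraints, the two thresholds are known to agree for bounded rank-one priors (Lelarge and Miolane, 2019; El Alaoui et al., 2020). For low-degree polynomials, separate lower bounds place both at the spectral threshold (Kunisky et al., 2019; Sohn and Wein, 2025). Neither approach applies to an arbitrary efficient algorithm. Wein (2025) surveys the relations between these tasks.

We next turn to reductions. An estimator can be validated on held-out data, so hardness of detection implies hardness of recovery. Ding et al. (2025) and Li (2026) develop refined versions of this argument. Closest to our work, Nagda and Wein (2026), building on Nagda and Raghavendra (2025), treat the rank-one model with a finitely supported prior. They boost any test that beats linear spectral statistics to a strong test, with slightly superpolynomial overhead. All of these reductions output a test.

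Reductions from a test to an estimator are known for planted clique (Alon et al., 2007; Hirahara and Shimizu, 2024) and for random local functions (Applebaum, 2013). They lose fixed constant or polynomial factors in the parameters. In (1.1), the entire conjectured hard phase lies within a constant factor of the spectral threshold, so such losses are not affordable. To our knowledge, no reduction in this direction was known for (1.1).

### 1.2 Contributions of this paper

We give a polynomial-time black-box reduction that turns a test into an estimator and loses only a factor $1-\varepsilon$ in signal strength. It holds for each signal separately, up to a relabeling of the coordinates, and it does not use the prior. It is built on three insights.

**Insight 1:** Against a permutation-equivariant estimator, an eigenvector of $\Theta$ with eigenvalue $\theta$ behaves like an eigenvector of $Y/\sqrt n$ with eigenvalue $\theta+1/\theta$. The error is a second derivative of the estimator along the signal, which we call its *curvature*. For $\theta<1$, the value $\theta+1/\theta$ lies outside the spectrum, so correlation forces curvature.

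**Insight 2:** Correlation is quadratic in the signal vector, whereas curvature is cubic. As a result, curvature of size $a$ exposes a computable subspace that holds a fraction of order $a^{2/3}$ of a signal direction.

**Insight 3:** We can select subspaces on one part of the data and validate them on an independent part. This improves the correlation from $a$ to nearly $a^{2/3}$. The step can be iterated until the correlation is constant, at polynomial total cost, and the gradient of a smoothed test is enough to start it.

Section 2 formalizes Insights 1 and 2. Section 3 formalizes Insight 3 and states the main theorems. Section 4 applies them to i.i.d. priors, and Section 5 is a discussion. Proofs are in the appendices.

## 2 The curvature of an estimator

### 2.1 The model

Throughout, $W$ and its variants are GOE matrices. That is, they are symmetric, with independent $N(0,1)$ entries above the diagonal and $N(0,2)$ entries on it. Let $\mathbb P_\Theta$ be the law of (1.1), and let $\bar Y=Y/\sqrt n$. We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm, and $\langle\cdot,\cdot\rangle$ for the Frobenius inner product.

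Fix $B\ge1$ and $\varepsilon\in(0,1/2)$. Let $V$ be the range of $\Theta$, and let $\Pi$ be the orthogonal projector onto $V$.

**Condition 1.** The matrix $\Theta\succeq0$ is nonzero, and

1. its nonzero eigenvalues lie in $[1/B,\,1-\varepsilon]$;
2. $\Pi_{ii}\le B/n$ for every $i$;
3. $|\Pi\mathbf 1|\le n^{1/6}$, where $\mathbf 1$ is the all-ones vector.

Part 2 implies that $\Theta$ has rank $r\le B$. Part 3 says that the signal is nearly centered. We assume Condition 1 throughout Sections 2 and 3. There, constants $C,c>0$ depend only on $(B,\varepsilon)$, and $n$ is sufficiently large in terms of the fixed parameters. Algorithms may use exact real arithmetic, Gaussian sampling and eigendecompositions, at polynomial cost.

A *test* is a randomized map $f(Y)\in\{0,1\}$. An *estimator* is a randomized map $M(Y)\in\mathbb R^{n\times n}$ with $\|M(Y)\|_F\le1$. We call $M$ *equivariant* if $M(\tau Y\tau^\top)$ has the law of $\tau M(Y)\tau^\top$ for every $Y$ and every permutation matrix $\tau$. *Invariant* tests are defined analogously. Any procedure becomes equivariant or invariant if we relabel its input at random and undo the relabeling on its output. Its performance is then averaged over relabelings of $\Theta$.

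We say that $M$ has *correlation $a$ at level $s$* if it is equivariant and
$$\mathbb E_{Y\sim\mathbb P_{s\Theta}}\langle M(Y),\Theta\rangle\ge a .$$
The trivial estimator $Y/\|Y\|_F$ has correlation of order $n^{-1/2}$.

We repeatedly use Gaussian thinning, also called cloning (Brennan et al., 2018; Rasines and Young, 2023). If $Y\sim\mathbb P_\Theta$, $W'$ is independent of $Y$, and $\rho^2+\sigma^2=1$, then
$$\rho Y+\sigma W'\sim\mathbb P_{\rho\Theta}\quad\text{and}\quad\sigma Y-\rho W'\sim\mathbb P_{\sigma\Theta}\quad\text{are independent.}\tag{2.1}$$
In particular, the level of an observation can always be lowered.

### 2.2 An approximate eigenvalue equation

Fix an estimator $M$, a level $s\in[1/2,1]$, and $\sigma\in(0,1/2]$. For independent $W,W_0,W_1,W_2$, define
$$Z=s\sqrt n\,\Theta+\sqrt{1-2\sigma^2}\,W,\qquad M_\ell=M(Z+\sigma W_0+\sigma W_\ell),\quad \ell=1,2. \tag{2.2}$$
The two calls use independent internal randomness, and each input has law $\mathbb P_{s\Theta}$. Define a trilinear map $T$ with values in $\mathbb R^n$, and a matrix $\Gamma$, by
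$$T(v,z,z')_i=\mathbb E\big[(M_1v)_i\,(W_0z)_i\,(W_1z')_i\mid Z\big],$$
$$\Gamma=\mathbb E\big[M_1^\top M_1+W_1\operatorname{Diag}(M_1M_2^\top)\,W_2\mid Z\big],\tag{2.3}$$
where $\operatorname{Diag}$ keeps only the diagonal.

The map $T$ records second derivatives of row $i$ of the smoothed estimator with respect to row $i$ of the data. The second term of $\Gamma$ is an average outer product of gradients, as in Samarov (1993). The *curvature* of $M$ is the random variable
$$\Lambda=\max_{v_1,v_2,v_3}|T(v_1,v_2,v_3)|+\max_v\,(v^\top\Gamma v)^{3/2},$$
where the maxima are over unit vectors in $V$.

**Lemma 1.** *Let $M$ be equivariant, let $Y\sim\mathbb P_{s\Theta}$, and let $u$ be a unit eigenvector of $s\Theta$ with eigenvalue $\theta>0$. Then*
$$\Big|\mathbb E\,u^\top\big(\bar Y-(\theta+\theta^{-1})I\big)M(Y)\,u\Big|\le C\Big(n^{-1/2}+\sigma^{-2}(\mathbb E\Lambda^2)^{1/2}\Big).$$

We apply Lemma 1 along a power iteration. Put $\mu_0=2+\varepsilon^2/2$ and
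$$M^{[t]}(Y)=\mathbb 1\{\|\bar Y\|\le\mu_0\}\,(\bar Y/\mu_0)^tM(Y).$$
Let $N_t$ be obtained from $M^{[t]}$ by zeroing every row whose squared norm exceeds $L/n$. Then $N_t$ is an equivariant estimator that makes one call to $M$.

**Lemma 2.** *There are constants $C_1,c_1>0$ with the following property. Suppose that $M$ has correlation $a\in[C_1n^{-1/2},1/2]$ at level $s$. Take $L=(C_1/a)^4$ and $t_*=\lceil20\varepsilon^{-2}\log(4B/a)\rceil$. Then for some $0\le t<t_*$, the curvature of $N_t$ satisfies*
$$(\mathbb E\Lambda^2)^{1/2}\ge2c_1\sigma^2a.$$

### 2.3 From curvature to a subspace

The curvature depends on the unknown space $V$. In contrast, $\Gamma$ can be estimated from $Z$ by sampling. The next lemma shows that a large curvature forces some leading eigenspace of this estimate to overlap with $V$.

**Lemma 3.** *We have $\Gamma\succeq0$, $\operatorname{tr}\Gamma\le3$, and $\Lambda\le9$. Let $\hat\Gamma$ be symmetric with $\|\hat\Gamma-\Gamma\|\le\eta$, where $0<\eta\le1$, and let $P_R$ project onto its $R$ leading eigenvectors. If $\beta\ge0$ and $K\ge1$ satisfy*
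$$\|P_R\Pi\|^2\le\beta+K\sqrt{R/n}\qquad\text{for all }1\le R\le n,\tag{2.4}$$
*then $\Lambda\le C\big(\beta^{3/2}+K^{3/2}n^{-1/2}+\sqrt\eta\big)$.*

The term $\sqrt{R/n}$ in (2.4) is the noise level of principal component analysis within a subspace of dimension $R$. Thus, a violation of (2.4) can be exploited using independent data.

## 3 Polynomial-time recovery

### 3.1 Recovery from a weak estimator

Algorithm 1 performs one boosting step. Its sample sizes $m$ and $n_{\rm rep}$ are specified in Appendix B.4. The use of many correlated noisy copies in Step 2 to raise a small success probability also appears in Nagda and Wein (2026).

> **Algorithm 1: one step of curvature boosting**
>
> **Input:** An estimator $M$, parameters $(a,\sigma,\xi)$, and $Y\sim\mathbb P_{s'\Theta}$, where $s'=s/(1-3\sigma^2)$.
>
> 1. With $\rho=\sqrt{1-\sigma^2}$, use (2.1) to split $Y$ into $Y^{\rm sel}\sim\mathbb P_{\rho s'\Theta}$ and $Y^{\rm val}\sim\mathbb P_{\sigma s'\Theta}$.
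> 2. Put $\rho_1=(1-3\sigma^2)/(\rho\sqrt{1-2\sigma^2})$. Repeat $n_{\rm rep}$ times:
>    - Draw a fresh $W'$, and set $Z=\sqrt{1-2\sigma^2}\,\big(\rho_1Y^{\rm sel}+\sqrt{1-\rho_1^2}\,W'\big)$.
>    - For each $0\le t<t_*$, estimate the matrix (2.3) for $N_t$ from $m$ samples. Add its projectors $P_1,\dots,P_n$ to a list.
> 3. Over listed projectors $P$ and unit vectors $v$ in the range of $P$, maximize $v^\top Y^{\rm val}v-2\sqrt{\operatorname{rank}P}$.
>
> **Output:** The maximizing vector $v$.

**Lemma 4.** *There are constants $C_*,c_*>0$ with the following property. Suppose that $M$ has correlation $a\le1/2$ at level $s\ge1/2$, that $s'\le1$, and that*
$$\max\{a^{1/10},1/\log n\}\le\sigma\le\tfrac12,\qquad a\ge C_*\sigma^{-4}n^{-1/2},\qquad \tfrac1n\le\xi\le\tfrac1{10}.\tag{3.1}$$
*Then, with probability at least $1-3\xi$, the output of Algorithm 1 satisfies*
$$v^\top\Theta v\ge c_*(\sigma^2a)^{2/3}.$$
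*The algorithm makes at most $(a\xi)^{-C/\sigma^2}\log n$ calls to $M$, with polynomially many further operations per call.*

About $\log\log n$ steps lead from $n^{-1/2}$ to a constant. Their costs multiply, but the product is polynomial, because each step is cheaper when $a$ is larger.

**Theorem 1 (Recovery from a weak estimator).** *For every $(B,\varepsilon)$, there are constants $A,c>0$ and a randomized polynomial-time oracle algorithm with the following property. Let $\Theta$ satisfy Condition 1, and let $M$ have correlation $An^{-1/2}$ at level $1-\varepsilon/2$. Given $Y\sim\mathbb P_\Theta$ and oracle access to $M$, the algorithm returns a unit vector $v$ with*
$$\Pr(v^\top\Theta v\ge c)\ge1-3/n.$$

The hypothesis exceeds the performance of the trivial estimator by only a constant factor.

### 3.2 Recovery from a test

A test meets this hypothesis once it is smoothed, passed through a suitable function, and differentiated.

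**Lemma 5.** *For all $\alpha\in(0,1]$ and $A>0$, there is $\delta=\delta(\alpha,A,\varepsilon)>0$ with the following property. Suppose that an invariant test $f$ satisfies*
$$\mathbb P_0(f=1)\le\delta\qquad\text{and}\qquad\mathbb P_{(1-\varepsilon)\Theta}(f=1)\ge\alpha.\tag{3.2}$$
*Then an estimator with correlation $An^{-1/2}$ at level $1-\varepsilon/2$ can be computed in polynomial time from $n^4$ calls to $f$, without knowledge of $\Theta$.*

Combining Lemma 5 with Theorem 1 gives our main result.

**Theorem 2 (Recovery from a test).** *For every $(B,\varepsilon,\alpha)$, there are constants $\delta,c>0$ and a randomized polynomial-time oracle algorithm with the following property. Let $\Theta$ satisfy Condition 1, and let $f$ be an invariant test satisfying (3.2). Given $Y\sim\mathbb P_\Theta$ and oracle access to $f$, the algorithm returns a unit vector $v$ with*
$$\Pr(v^\top\Theta v\ge c)\ge1-3/n.$$

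Nothing is assumed about the behavior of $f$ under distributions other than the two in (3.2).

## 4 Application to i.i.d. priors

Let $\pi$ be a fixed distribution on $\mathbb R^r$ with bounded support, mean zero, and nonsingular covariance. Let $X\in\mathbb R^{n\times r}$ have i.i.d. rows drawn from $\pi$. Put $\Theta_X=XX^\top/\|X\|^2$, with $\Theta_0=0$. At signal-to-noise ratio $\lambda$, we observe $Y\sim\mathbb P_{\lambda\Theta_X}$. This setting includes sparse PCA with linear sparsity, and the symmetric assortative Gaussian block model with any fixed number of communities.

Consider three tasks, with probabilities now taken over $X$ as well.

- **(D)** Distinguish $Y$ from $W$, with both error probabilities tending to zero.
- **(R)** For some fixed $c>0$, find a unit vector $v$ with $\Pr(v^\top\Theta_Xv\ge c)\to1$.
- **(E)** Compute an estimator $M$ with $\sqrt n\,\mathbb E\langle M,\Theta_X\rangle\to\infty$.

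Fix a class of running times that contains the polynomials and is closed under multiplication by them. Examples are polynomial time and time $\exp(O(n^\kappa))$ for fixed $\kappa>0$. Let $\lambda_D,\lambda_R,\lambda_E$ be the infima of the values of $\lambda$ at which the respective tasks can be solved within this class.

**Corollary 1 (Equality of the computational thresholds).** *We have $\lambda_D=\lambda_R$. If $\pi$ has finite support, then also $\lambda_E=\lambda_R$.*

In particular, the conjectures $\lambda_D=1$ and $\lambda_R=1$ are equivalent for each prior.

Hardness of recovery also determines the exact power of efficient tests. Let $r=1$, let $\pi$ have finite support, and let $0<\lambda<\lambda'<1$. At size $x$, the optimal linear spectral statistic has limiting power
$$\phi_\lambda(x)=1-\Phi\Big(\Phi^{-1}(1-x)-\sqrt{-\tfrac12\log(1-\lambda^2)}\Big).$$
Suppose that, for all large $n$, a test at $\lambda$ has size at most $x$ and power exceeding $\phi_\lambda(x)$ by a fixed positive amount. Nagda and Wein (2026) prove that it yields strong detection at any fixed ratio in $(\lambda,1)$, with running time multiplied by $n^{O(d_n)}$, for any sequence $d_n\to\infty$. By Corollary 1, such a test also solves (R) at $\lambda'$, with overhead of the same form.

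## 5 Discussion

We have shown that the spiked Wigner model has no computational gap between detection and recovery. For finitely supported priors there is also no intermediate phase of estimation: as soon as correlation $\omega(n^{-1/2})$ is efficiently achievable, constant overlap is achievable at every larger signal-to-noise ratio.

Our results have several limitations. They identify two thresholds without proving that either equals one, and they make no claim at the threshold itself. The degree of the polynomial running time depends on $(B,\varepsilon)$ and is large. Finally, the proof uses Gaussian noise and a delocalized, positive semidefinite signal. We do not treat unbounded priors or spiked covariance models.

## References

- Alon, N., Andoni, A., Kaufman, T., Matulef, K., Rubinfeld, R. and Xie, N. (2007). Testing $k$-wise and almost $k$-wise independence. *STOC*.
- Applebaum, B. (2013). Pseudorandom generators with long stretch and low locality from random local one-way functions. *SIAM J. Comput.*
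- Baik, J., Ben Arous, G. and Péché, S. (2005). Phase transition of the largest eigenvalue for nonnull complex sample covariance matrices. *Ann. Probab.*
- Bakry, D. and Ledoux, M. (1996). Lévy–Gromov's isoperimetric inequality for an infinite dimensional diffusion generator. *Invent. Math.*
- Banks, J., Moore, C., Vershynin, R., Verzelen, N. and Xu, J. (2018). Information-theoretic bounds and phase transitions in clustering, sparse PCA, and submatrix localization. arXiv:1607.05222.
- Benaych-Georges, F. and Nadakuditi, R. R. (2011). The eigenvalues and eigenvectors of finite, low rank perturbations of large random matrices. *Adv. Math.*
- Borell, C. (1982). Positivity improving operators and hypercontractivity. *Math. Z.*
- Brennan, M., Bresler, G. and Huleihel, W. (2018). Reducibility and computational lower bounds for problems with planted sparse structure. arXiv:1806.07508.
- Bresler, G. and Jiang, T. (2023). Detection-recovery and detection-refutation gaps via reductions from planted clique. arXiv:2306.17719.
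- Davidson, K. and Szarek, S. (2001). Local operator theory, random matrices and Banach spaces. *Handbook of the Geometry of Banach Spaces*.
- Ding, J., Hua, Y., Slot, L. and Steurer, D. (2025). Low degree conjecture implies sharp computational thresholds in stochastic block model. arXiv:2502.15024.
- El Alaoui, A., Krzakala, F. and Jordan, M. (2020). Fundamental limits of detection in the spiked Wigner model. *Ann. Statist.*
- Hirahara, S. and Shimizu, N. (2024). Planted clique conjectures are equivalent. *STOC*.
- Kunisky, D., Wein, A. and Bandeira, A. (2019). Notes on computational hardness of hypothesis testing. arXiv:1907.11636.
- Lelarge, M. and Miolane, L. (2019). Fundamental limits of symmetric low-rank matrix estimation. arXiv:1611.03888.
- Lesieur, T., Krzakala, F. and Zdeborová, L. (2017). Constrained low-rank matrix estimation. arXiv:1701.00858.
- Li, Z. (2026). Algorithmic contiguity from low-degree heuristic II: predicting detection-recovery gaps. arXiv:2604.17410.
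- Nagda, A. and Raghavendra, P. (2025). On optimal distinguishers for planted clique. arXiv:2505.01990.
- Nagda, A. and Wein, A. (2026). From weak to strong testing in Gaussian models. arXiv:2609.36050.
- Rasines, D. G. and Young, G. A. (2023). Splitting strategies for post-selection inference. *Biometrika*.
- Samarov, A. (1993). Exploring regression structure using nonparametric functional estimation. *J. Amer. Statist. Assoc.*
- Schramm, T. and Wein, A. (2022). Computational barriers to estimation from low-degree polynomials. arXiv:2008.02269.
- Sohn, Y. and Wein, A. (2025). Sharp phase transitions in estimation with low-degree polynomials. arXiv:2502.14407.
- Tropp, J. (2012). User-friendly tail bounds for sums of random matrices. *Found. Comput. Math.*
- Wein, A. (2025). Computational complexity of statistics: new insights from low-degree polynomials. arXiv:2506.10748.

## Appendix A: Supporting results

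**Fact A.1 (Gaussian shifts).** For symmetric $D$, let $\mathcal L(D)=\exp(\frac12\langle D,W\rangle-\frac14\|D\|_F^2)$. For bounded $F$,
$$\mathbb EF(W+D)=\mathbb E[F(W)\mathcal L(D)],\qquad \mathbb E[\mathcal L(D)\mathcal L(D')]=e^{\langle D,D'\rangle/2}.$$
The derivative of $\mathbb EF(W+tD)$ at $t=0$ is $\frac12\mathbb E[F(W)\langle D,W\rangle]$.

**Fact A.2 (Extreme eigenvalues).** An $R\times R$ GOE matrix has norm above $2\sqrt R+y$ with probability at most $2e^{-y^2/4}$ (Davidson and Szarek, 2001). Suppose that $\Theta\succeq0$ has fixed nonzero eigenvalues, the largest being $\theta$. Then $\lambda_{\max}(\Theta+W/\sqrt n)$ converges in probability to $2$ if $\theta\le1$, and to $\theta+1/\theta$ otherwise (Benaych-Georges and Nadakuditi, 2011).

Under Condition 1, at any level $s\le1$, we have $W/\sqrt n\preceq\bar Y\preceq\Pi+W/\sqrt n$. The law of the spectrum of the last matrix depends only on $n$ and $r\le B$. Hence Fact A.2 and Gaussian concentration give
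$$\Pr(\|\bar Y\|>\mu_0)\le e^{-cn}.\tag{A.1}$$

**Fact A.3 (Matrix Hoeffding; Tropp, 2012).** Consider $m$ i.i.d. symmetric $n\times n$ matrices of norm at most $b$. Their average differs from its mean by more than $x$ in operator norm with probability at most $2n\exp(-mx^2/(32b^2))$.

**Fact A.4 (Reverse hypercontractivity; Borell, 1982).** Let $G,G'$ be $\rho$-correlated standard Gaussian vectors, with $0\le\rho<1$. For functions $g,h$ with values in $[0,1]$,
$$\mathbb E[h(G)g(G')]\ge\|h\|_{1-\rho}\|g\|_{1-\rho}\ge(\mathbb Eh\cdot\mathbb Eg)^{1/(1-\rho)}.$$

## Appendix B: Proofs of main text results

### B.1 Proof of Lemma 1

Replacing $\Theta$ by $s\Theta$ and $B$ by $2B$, we may assume that $s=1$. In the spirit of the cavity method, we study the effect of changing one coordinate of the signal.

Write $f_i(Y)=(M(Y)u)_i$ and $m_i=(\mathbb E|M^\top e_i|^2)^{1/2}$. Then $\|f_i\|_{L^2}\le m_i$, $\sum_im_i\le\sqrt n$, and $\sum_j|u_j|\le\sqrt n$. Since $\Theta\preceq\Pi$ and $uu^\top\preceq\Pi$, we also have $|\Theta_{ij}|\le C/n$ and $|u_i|\le C/\sqrt n$.

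**Swapping two coordinates.** Put $D_i(z)=e_iz^\top+ze_i^\top$, so that $\frac12\langle D_i(z),W\rangle=(Wz)_i$. For indices $i,j$, let $d=e_i-e_j$, and let $\tau=I-dd^\top$ be the corresponding transposition. Define
$$z_{ij}=\sqrt n\,\Theta(e_j-e_i)\in V,\qquad E_{ij}=-D_j(z_{ij})+\sqrt n\,(d^\top\Theta d)\,dd^\top .$$
The entries of $z_{ij}$ are $O(n^{-1/2})$, so $|z_{ij}|\le C$. Expanding $\tau\Theta\tau$ gives
$$\sqrt n(\tau\Theta\tau-\Theta)=D_i(z_{ij})+E_{ij}.$$
This matrix has bounded Frobenius norm, and $|\tau u-u|\le C/\sqrt n$. Equivariance and Fact A.1 therefore give
$$\mathbb Ef_j=\mathbb E\big[(M(\tau Y\tau)\tau u)_i\big]=\mathbb E\big[f_i\,\mathcal L(D_i(z_{ij})+E_{ij})\big]+O(m_i/\sqrt n).$$
Multiplying by $u_j/n$ and summing over $i$ and $j$,
$$\mathbb Eu^\top Mu=\frac1n\sum_{i,j}u_j\,\mathbb E\big[f_i\,\mathcal L(D_i(z_{ij})+E_{ij})\big]+O(n^{-1/2}).\tag{B.1}$$

**Removing $E_{ij}$.** Fix $i$, and put $\Delta_j=\mathcal L(D_i(z_{ij})+E_{ij})-\mathcal L(D_i(z_{ij}))$. Then $\Delta_i=0$ and $\mathbb E\Delta_j^2\le C$.

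For $j\ne k$, we have $\langle D_j(z),D_k(z')\rangle=2z_kz'_j$. Moreover, the second term of $E_{ij}$ has at most four nonzero entries, each $O(n^{-1/2})$. Hence, for distinct $i,j,k$,
$$\langle E_{ij},E_{ik}\rangle=O(1/n),\qquad\langle E_{ij},D_i(z_{ik})\rangle=O(1/n).$$
By Fact A.1, $\mathbb E\Delta_j\Delta_k$ is then a bounded factor times $e^{O(1/n)}-e^{O(1/n)}-e^{O(1/n)}+1$, and so is $O(1/n)$. It follows that
$$\mathbb E\Big(\sum_ju_j\Delta_j\Big)^2\le C+\frac Cn\Big(\sum_j|u_j|\Big)^2\le C.$$
By Cauchy–Schwarz, removing $E_{ij}$ changes (B.1) by at most $C\sum_im_i/n\le Cn^{-1/2}$. Writing $\psi_i(z)=\mathbb Ef_i(Y+D_i(z))$, we obtain
$$\mathbb Eu^\top Mu=\frac1n\sum_{i,j}u_j\,\psi_i(z_{ij})+O(n^{-1/2}).\tag{B.2}$$

**Expanding to second order.** Let $z\in V$ with $|z|\le C$, and represent $Y$ as $Z+\sigma W_0+\sigma W_1$. Apply the derivative formula of Fact A.1 once in $W_0$ and once in $W_1$. This shows that $\frac{d^2}{dt^2}\psi_i(tz)$ equals $\sigma^{-2}$ times the expectation of $T(u,z,z)_i$, with $Z$ shifted by $tD_i(z)$.

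For $t\in[0,1]$, the likelihood ratio of this shift has bounded $L^2$ norm, because $1-2\sigma^2\ge1/2$. Let $w_1,\dots,w_r$ be an orthonormal basis of $V$, and put $\kappa_i^2=\sum_{k,l}\mathbb E\,T(u,w_k,w_l)_i^2$. Taylor's theorem and Cauchy–Schwarz give
$$\big|\psi_i(z)-\mathbb Ef_i-\mathbb E[f_i\,(Wz)_i]\big|\le C\sigma^{-2}\kappa_i ,$$
where $W=Y-\sqrt n\,\Theta$ here and below. Since $\sum_i\kappa_i^2\le r^2\,\mathbb E\Lambda^2$, these remainders contribute at most $C\sigma^{-2}(\mathbb E\Lambda^2)^{1/2}$ to (B.2).

**Summing the leading terms.** We have $\sum_ju_jz_{ij}=\theta\sqrt n\,u-(\mathbf 1^\top u)\sqrt n\,\Theta e_i$. The terms of orders zero and one in (B.2) thus sum to
$$\frac{\theta}{\sqrt n}\,\mathbb E\,u^\top WMu+\frac{\mathbf 1^\top u}{n}\sum_i\mathbb E\Big[f_i\big(1-\sqrt n\,(W\Theta e_i)_i\big)\Big].$$
The factor multiplying $f_i$ has bounded $L^2$ norm, and $|\mathbf 1^\top u|\le n^{1/6}$. The second term is therefore at most
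$$Cn^{-1/3}(\mathbb E|Mu|^2)^{1/2}\le Cn^{-1/2}+C(\mathbb E|Mu|^2)^{3/2}\le Cn^{-1/2}+C\,\mathbb E\Lambda$$
in absolute value. The first step is Young's inequality. The second uses Jensen's inequality and $\mathbb E|Mu|^2\le\mathbb Eu^\top\Gamma u$, which follows from (B.3) below.

Finally, $u^\top W/\sqrt n=u^\top\bar Y-\theta u^\top$. We have thus shown that
$$\big|(1+\theta^2)\,\mathbb Eu^\top Mu-\theta\,\mathbb Eu^\top\bar YMu\big|\le C\big(n^{-1/2}+\sigma^{-2}(\mathbb E\Lambda^2)^{1/2}\big).$$
Dividing by $\theta\ge c$ completes the proof. ∎

### B.2 Proof of Lemma 2

The matrix $\Theta$ has at most $B$ nonzero eigenvalues, each at most one. Hence some unit eigenvector $u\in V$ satisfies $\mathbb Eu^\top Mu\ge a/B$. Its eigenvalue $\theta$ in $s\Theta$ is at most $1-\varepsilon$, so $\mu:=\theta+1/\theta\ge2+\varepsilon^2$.

Put $b_t=\mathbb Eu^\top M^{[t]}u$ and $b=a/(2B)$. Then $|b_t|\le1$, and $b_0\ge b$ by (A.1). By definition,
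$$\mu_0b_{t+1}-\mu b_t=\mathbb E\,u^\top(\bar Y-\mu I)M^{[t]}u .$$

We first replace $M^{[t]}$ by $N_t$. The vector $w=(\bar Y-\mu I)u=(\theta-\mu)u+Wu/\sqrt n$ satisfies $\mathbb E\sum_iw_i^4\le C/n$. At most $n/L$ rows are zeroed in forming $N_t$, so
$$\mathbb E\big|w^\top(M^{[t]}-N_t)u\big|\le(n/L)^{1/4}\,\mathbb E\Big(\sum_iw_i^4\Big)^{1/4}\le CL^{-1/4}.$$
Let $\Lambda_t$ be the curvature of $N_t$. Lemma 1 now yields
$$\mu_0b_{t+1}\ge\mu b_t-C\big(L^{-1/4}+n^{-1/2}+\sigma^{-2}(\mathbb E\Lambda_t^2)^{1/2}\big).$$

Suppose that the conclusion fails for every $t<t_*$. For $C_1$ large and $c_1$ small, the subtracted term is then at most $\varepsilon^2b/4$. By induction, $b_t\ge b$ and
$$b_{t+1}\ge\frac{2+3\varepsilon^2/4}{2+\varepsilon^2/2}\,b_t\ge(1+\varepsilon^2/10)\,b_t .$$
Hence $b_{t_*}\ge be^{t_*\varepsilon^2/20}\ge2$, a contradiction. ∎

### B.3 Proof of Lemma 3

**Controlling $T$ by $\Gamma$.** Define $J_i=\mathbb E[(M_1^\top e_i)(W_1e_i)^\top\mid Z,W_0]$. Given $(Z,W_0)$, the pairs $(M_1,W_1)$ and $(M_2,W_2)$ are i.i.d. Therefore,
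$$\Gamma=\mathbb E[M_1^\top M_1\mid Z]+\sum_i\mathbb E[J_i^\top J_i\mid Z]\succeq0.\tag{B.3}$$
The coordinates of $W_1e_i$ are independent and centered, with variance at most two. Bessel's inequality gives $\|J_i\|_F^2\le2\,\mathbb E[|M_1^\top e_i|^2\mid Z,W_0]$, and so $\operatorname{tr}\Gamma\le3$.

Apply Cauchy–Schwarz first to the definition of $T$, and then to the identity $T(v,z,z')_i=\mathbb E[(v^\top J_iz')(W_0z)_i\mid Z]$. This gives
$$|T(v,z,z')|^2\le4\,(v^\top\Gamma v)|z|^2|z'|^2,\qquad|T(v,z,z')|^2\le2\,(z'^\top\Gamma z')|v|^2|z|^2 .$$
Exchanging $W_0$ and $W_1$ shows that $T$ is symmetric in its last two arguments. Thus, for each $k\in\{1,2,3\}$,
$$|T(v_1,v_2,v_3)|\le2\,(v_k^\top\Gamma v_k)^{1/2}\prod_{l\ne k}|v_l| .\tag{B.4}$$
In particular, $\Lambda\le2\sqrt3+3\sqrt3\le9$.

**Summing over scales.** Choose the integer $J$ with $2^J\le\min\{n,1/\eta\}<2^{J+1}$. For $0\le j\le J$, let $Q_j=P_{2^j-1}$, so that $Q_0=0$. The $2^j$-th eigenvalue of $\hat\Gamma$ is at most $3\cdot2^{-j}+\eta\le4\cdot2^{-j}$. Hence
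$$w^\top\Gamma w\le5\cdot2^{-j}|w|^2\qquad\text{whenever }Q_jw=0.\tag{B.5}$$
By (2.4), for $j<J$, every unit vector $v\in V$ satisfies $|Q_{j+1}v|^2\le\beta_j:=\beta+K\sqrt{2^{j+1}/n}$.

Fix unit vectors $v_1,v_2,v_3\in V$, and let $T_j=T(Q_jv_1,Q_jv_2,Q_jv_3)$. The difference $T_{j+1}-T_j$ is a sum of three terms. In each, one argument is $(Q_{j+1}-Q_j)v_k$, and all three arguments have norm at most $\sqrt{\beta_j}$. By (B.4) and (B.5),
$$|T_{j+1}-T_j|\le C2^{-j/2}\beta_j^{3/2}.$$
In the same way, $|T(v_1,v_2,v_3)-T_J|\le C2^{-J/2}$. Since $T_0=0$, summing gives
$$|T(v_1,v_2,v_3)|\le C\big(\beta^{3/2}+K^{3/2}n^{-3/4}2^{J/4}+2^{-J/2}\big)\le C\big(\beta^{3/2}+K^{3/2}n^{-1/2}+\sqrt\eta\big).$$

For the other part of $\Lambda$, expand a unit vector $v\in V$ in the eigenbasis of $\hat\Gamma$:
$$v^\top\Gamma v\le\eta+4\sum_{j<J}2^{-j}\beta_j+4\cdot2^{-J}\le C(\beta+Kn^{-1/2}+\eta).$$
Raising this to the power $3/2$ completes the proof. ∎

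### B.4 Proof of Lemma 4

For a small constant $c_2>0$, set
$$\zeta=c_1\sigma^2a,\qquad K=8B/\sigma,\qquad\beta=c_2\zeta^{2/3},\qquad\eta=c_2\zeta^2.$$
Call a projector $P$ *good* if $\|P\Pi\|^2>\beta+K\sqrt{\operatorname{rank}(P)/n}$. If $c_2$ is small and $C_*$ is large, then (3.1) makes the upper bound in Lemma 3 smaller than $\zeta$. Thus, whenever $\Lambda\ge\zeta$ and $\|\hat\Gamma-\Gamma\|\le\eta$, one of $P_1,\dots,P_n$ is good.

**Estimating $\Gamma$.** Given $Z$, draw $m$ independent copies of the matrix inside the expectation (2.3), for the estimator $N_t$. Symmetrize each copy, and replace it by zero if $\max\{\|W_1\|,\|W_2\|\}>3\sqrt n$. Let $\hat\Gamma$ be the average.

Rows of $N_t$ have squared norm at most $L/n$. Each copy therefore has norm at most $1+L\|W_1\|\|W_2\|/n$ before truncation, and at most $10L$ afterwards. By Fact A.2, the truncation bias is at most $CLe^{-cn}$. This is at most $\eta/2$, since $L$ and $1/\eta$ are polynomial in $n$. With $m=\lceil CL^2\eta^{-2}\log n\rceil$, Fact A.3 gives $\|\hat\Gamma-\Gamma\|\le\eta$ with conditional probability at least $1/2$.

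**Finding a good projector.** In each repetition, $Z$ has the law (2.2). For the index $t$ from Lemma 2, we have $\mathbb E\Lambda^2\ge4\zeta^2$ and $\Lambda\le9$. Hence $\Pr(\Lambda\ge\zeta)\ge\zeta^2/27$, and one repetition lists a good projector with probability at least $p=\zeta^2/54$.

Let $g$ be the success probability given $Z$, viewed as a function of the standardized noise in $Z$. This noise is $\rho_1$-correlated with the noise in $Y^{\rm sel}$, and $0<\rho_1\le\sqrt{1-3\sigma^2}\le1-\sigma^2$.

Put $q=(p\xi)^{1/\sigma^2}$, and let $h$ be the indicator of the event $\mathbb E[g\mid Y^{\rm sel}]<q$. By Fact A.4,
$$q\ge\mathbb E[hg]\ge(p\,\mathbb Eh)^{1/\sigma^2},$$
so $\mathbb Eh\le\xi$. The repetitions are i.i.d. given $Y^{\rm sel}$. With $n_{\rm rep}=\lceil q^{-1}\log(1/\xi)\rceil$, the list thus contains a good projector with probability at least $1-2\xi$.

Since $\sigma\ge a^{1/10}$ and $a\le1/2$, the number of calls is $2m\,t_*n_{\rm rep}\le(a\xi)^{-C/\sigma^2}\log n$.

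**Validating.** The list is independent of $Y^{\rm val}=\sigma s'\sqrt n\,\Theta+W^{\rm val}$. By (3.1), it has at most $\exp(C\log^3n)$ members. Let $y=n^{1/8}$. By Fact A.2 and a union bound, with probability at least $1-\xi$, every listed $P$ satisfies
$$\|PW^{\rm val}P\|\le2\sqrt{\operatorname{rank}P}+y.$$

Consider a good projector of rank $R$. Its range contains a unit vector $w$ with $w^\top\Theta w\ge(\beta+K\sqrt{R/n})/B$. Since $s'\ge1/2$, the maximum in Step 3 is at least
$$\frac{\sigma\sqrt n}{2B}\Big(\beta+K\sqrt{R/n}\Big)-4\sqrt R-y=\frac{\sigma\sqrt n\,\beta}{2B}-y .$$
For the output $v$, the same maximum is at most $\sigma\sqrt n\,v^\top\Theta v+y$. By (3.1), $\sigma\sqrt n\,\beta\ge cn^{1/6}$, which dominates $y$. Hence $v^\top\Theta v\ge\beta/(4B)$, as required. ∎

### B.5 Proof of Theorem 1

Choose a constant $a_*>0$ so small that, for all $a\le a_*$,
$$c_*a^{0.8}\ge2a^{0.9},\qquad a^{-0.1}\ge32,\qquad 2a^{1/5}\le\varepsilon/20.$$
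Let $A=\max\{1,C_*(400/\varepsilon)^2\}$, $a_0=An^{-1/2}$ and $s_0=1-\varepsilon/2$. Define
$$a_{k+1}=a_k^{0.9},\qquad\sigma_k^2=\frac{\varepsilon}{400}\,0.95^k+a_k^{1/5},\qquad s_{k+1}=\frac{s_k}{1-3\sigma_k^2}.$$
Let $k_*$ be the last index with $a_k\le a_*$. Then $k_*=O(\log\log n)$.

**Checking the hypotheses of Lemma 4.** For $k\le k_*$, the numbers $a_k^{1/5}$ at least double at each step. Hence $\sum_{k\le k_*}\sigma_k^2\le\varepsilon/10$, which gives $\sigma_k\le1/2$ and $s_{k_*+1}\le1$. By construction, $\sigma_k\ge a_k^{1/10}$ and
$$a_k\sigma_k^4\ge(32\cdot0.95^2)^k(\varepsilon/400)^2a_0\ge C_*n^{-1/2}.$$
Lastly, $0.9^k\log(1/a_0)=\log(1/a_k)\ge1$. Thus $0.95^k\ge1/\log n$, and $\sigma_k\ge1/\log n$ for large $n$.

**Iterating.** Suppose that $k<k_*$ and that we have an estimator with correlation $a_k$ at level $s_k$. Run Algorithm 1 with $\xi=1/10$ on a randomly relabeled input, undo the relabeling, and return $vv^\top$. The hypotheses of Lemma 4 hold for every relabeling of $\Theta$. Since $v^\top\Theta v\ge0$ always, this equivariant estimator has correlation
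$$0.7\,c_*(\sigma_k^2a_k)^{2/3}\ge0.7\,c_*a_k^{0.8}\ge a_{k+1}$$
at level $s_{k+1}$.

For $k=k_*$, we lower the level of the input $Y$ to $s_{k_*+1}$ and run Algorithm 1 with $\xi=1/n$. Since $a_{k_*}>a_*^{10/9}$, the output satisfies $v^\top\Theta v\ge c_*a_*^{8/9}$ with probability at least $1-3/n$.

**Bounding the running time.** The numbers of calls in successive steps multiply. In the last step, $a_{k_*}$ and $\sigma_{k_*}$ are bounded below, so that step makes $n^{O(1)}$ calls. For the other steps, the logarithm of the product is at most
$$\sum_{k<k_*}\Big(\frac{C\log(1/a_k)}{\sigma_k^2}+\log\log n\Big)\le C\log n\sum_{k\ge0}\Big(\frac{0.9}{0.95}\Big)^k+C(\log\log n)^2=O(\log n).$$
The recursion tree therefore has polynomial size, and each call involves polynomially many further operations. ∎

### B.6 Proof of Lemma 5

Let $\sigma^2=\varepsilon/2$ and $\rho=\sqrt{1-\sigma^2}$. For $\omega\in[0,1]$, put
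$$Z_\omega=\omega(1-\varepsilon)\sqrt n\,\Theta+\rho W.$$
Since $(1-\varepsilon)/\rho\le1-\varepsilon/2$, we can generate $Z_\omega$ from an observation at level $1-\varepsilon/2$ by (2.1) and rescaling. Define
$$F(z)=\mathbb Ef(z+\sigma W'),\qquad H(z)=\mathbb E[f(z+\sigma W')W'].$$
For $\delta\le1$ and $x\in[0,1]$, let
$$G(x)=-\sqrt{2\log\frac3{x+\delta}},\qquad\text{so that}\qquad\frac1{G'(x)}=(x+\delta)\sqrt{2\log\frac3{x+\delta}} .$$
Our ideal estimator draws $\omega$ uniformly from $[0,1]$ and returns
$$M^*=G'(F(Z_\omega))\,H(Z_\omega)/\sqrt2.$$

**Bounding the norm.** We use an elementary form of a gradient bound of Bakry and Ledoux (1996). Suppose that $\varphi\in[0,1]$ has mean $p$, and that $g$ is standard normal. Jensen's inequality gives $\exp(t\,\mathbb E[\varphi g]/p)\le e^{t^2/2}/p$ for all $t>0$. Hence $\mathbb E[\varphi g]\le p\sqrt{2\log(1/p)}$.

Take $\varphi=(f(z+\sigma W')+\delta)/3$ and $g=\langle D,W'\rangle/\sqrt2$, where $D$ is symmetric with $\|D\|_F=1$. We obtain $\langle D,H\rangle/\sqrt2\le1/G'(F)$, and so $\|M^*\|_F\le1$.

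**Bounding the correlation.** By Fact A.1,
$$\frac{d}{d\omega}\mathbb E\,G(F(Z_\omega))=\frac{(1-\varepsilon)\sqrt n}{\sqrt2\,\sigma}\,\mathbb E[\langle M^*,\Theta\rangle\mid\omega].\tag{B.6}$$
Since $G'\le2/\delta$ and $\mathbb EF(Z_0)\le\delta$, we have $\mathbb E\,G(F(Z_0))\le G(0)+2$. Since $\mathbb EF(Z_1)\ge\alpha$, we have $\Pr(F(Z_1)\ge\alpha/2)\ge\alpha/2$. As $G$ is increasing,
$$\mathbb E\,G(F(Z_1))-\mathbb E\,G(F(Z_0))\ge\frac\alpha2\Big(\sqrt{2\log(3/\delta)}-\sqrt{2\log(6/\alpha)}\Big)-2 .$$
Choose $\delta$ so that the right-hand side is at least $2A/\sigma$. Integrating (B.6) gives $\mathbb E\langle M^*,\Theta\rangle\ge2An^{-1/2}$.

**Sampling.** Replace $F$ and $H$ by averages over $n^4$ draws of $W'$. The expected errors are at most $n^{-2}$ and, in Frobenius norm, $2/n$. The function $G'$ is bounded and Lipschitz on $[0,1]$, and $\|H\|_F\le\sqrt2$. The resulting matrix is thus within $O_\delta(1/n)$ of $M^*$ in expected Frobenius norm.

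Projecting onto the Frobenius unit ball does not increase this distance, and it produces an equivariant estimator. Since $\|\Theta\|_F\le\sqrt B$, its correlation is at least $An^{-1/2}$ for large $n$. ∎

### B.7 Proof of Corollary 1

By (2.1), each task remains solvable when $\lambda$ increases. By Fact A.2, the top eigenpair solves all three when $\lambda>1$. Hence all three thresholds are at most one.

Fix $0<\lambda_1\le1-\varepsilon$. Since $\Pi=X(X^\top X)^{-1}X^\top$ whenever $X$ has full rank, Hoeffding's inequality shows that $\lambda_1\Theta_X$ satisfies Condition 1, for a constant $B$, with probability $1-O(1/n)$.

**Recovery implies detection.** Suppose that (R) is solvable at $\lambda$, and let $\lambda'>\lambda$. Split the observation by (2.1) with $\rho=\lambda/\lambda'$, and compute $v$ from the first part. Given $(v,X)$, the statistic $v^\top Y^{\rm val}v$ is normal with variance two. Its mean is zero under the null, and $\sigma\lambda'\sqrt n\,v^\top\Theta_Xv$ under the alternative. Thresholding at $n^{1/4}$ solves (D). Hence $\lambda_D\le\lambda_R$.

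**Detection implies recovery.** Suppose that (D) is solvable at $\lambda<1$, and make the test invariant. Take $\varepsilon$ so small that $\lambda_1=\lambda/(1-\varepsilon)\le1-\varepsilon$. The size tends to zero. With probability tending to one, the power conditional on $X$ is at least $1/2$. Theorem 2, applied conditionally on $X$ with $\Theta=\lambda_1\Theta_X$, then solves (R) at $\lambda_1$. Letting $\varepsilon\downarrow0$ gives $\lambda_R\le\lambda_D$.

**Finitely supported priors.** Taking $M=vv^\top$ shows that $\lambda_E\le\lambda_R$. Conversely, suppose that (E) is solvable at $\lambda<1$ by an equivariant estimator. Take $\varepsilon$ so small that $\lambda_1=\lambda/(1-\varepsilon/2)\le1-\varepsilon$.

Call a multiset of $n$ rows *typical* if each atom of $\pi$ occurs within $C\sqrt{n\log n}$ of its expected number of times. For large $C$, this holds with probability $1-O(1/n)$, and it implies Condition 1. Therefore, for every large $n$, some typical multiset $\mathcal X_n$ satisfies the hypothesis of Theorem 1. That theorem gives recovery at $\lambda_1$ whenever the rows of $X$ form $\mathcal X_n$.

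Now let $\lambda'>\lambda_1$. Choose $\rho,\gamma\in(0,1)$ with $\rho\lambda'\sqrt\gamma>\lambda_1$, and let $n'=\lfloor\gamma n\rfloor$. Split an observation at $\lambda'$ by (2.1). For a set $S$ of $n'$ coordinates, the corresponding principal submatrix of $Y^{\rm sel}$ has law $\mathbb P_{\lambda_S\Theta_{X_S}}$ in dimension $n'$, where
$$\lambda_S=\rho\lambda'\sqrt{n/n'}\;\|X_S\|^2/\|X\|^2 .$$

In one trial, we draw $S$ uniformly, and we guess the row multisets of $X$ and $X_S$ uniformly from the polynomially many possibilities. If the guessed $\lambda_S$ is at least $\lambda_1$, we lower the level accordingly, run the algorithm of Theorem 1, and pad its output with zeros.

Suppose that $X$ is typical, with counts $(n_j)$, and that $\mathcal X_{n'}$ has counts $(k_j)$. The rows of $X_S$ form $\mathcal X_{n'}$ with probability
$$\frac{\prod_j\Pr\big(\mathrm{Bin}(n_j,n'/n)=k_j\big)}{\Pr\big(\mathrm{Bin}(n,n'/n)=n'\big)}\ge n^{-C},$$
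by Stirling's formula, since $|k_j-n_jn'/n|=O(\sqrt{n\log n})$. On this event, $\lambda_S\to\rho\lambda'\sqrt\gamma>\lambda_1$.

Among polynomially many trials, with probability tending to one, some trial draws such a set and guesses correctly. These draws are independent of the noise. The first such trial therefore returns a vector with $v^\top\Theta_Xv\ge c$, with probability tending to one.

Finally, we output the candidate that maximizes $v^\top Y^{\rm val}v$. With probability tending to one, the noise in these statistics is $O(\sqrt{\log n})$ uniformly over the candidates, while the signal of a successful candidate is of order $\sqrt n$. This solves (R) at $\lambda'$. Since $\lambda'$ can be taken arbitrarily close to $\lambda$, we conclude that $\lambda_R\le\lambda_E$. ∎
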